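\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\eproof}{\hfill$\Box$\par\medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}

\begin{document}

\title{Strichartz and spectral cluster estimates\\ in polyhedral domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.} We prove Strichartz estimates for the Schr\"odinger and wave groups, endpoints included, and $L^p$ bounds on spectral clusters for the Dirichlet and Neumann Laplacians on an arbitrary bounded polyhedron in $\R^n$. The exponents are those of a manifold without boundary. Such results were known for polygons. On a polyhedral cone we show that every $L^2\to L^q_tL^p_x$ estimate, $2\le p<\infty$, $q\ge2$, for functions of the Euclidean Laplacian remains valid. Outside a star-shaped polyhedron we obtain global Strichartz estimates without loss for the Dirichlet Schr\"odinger group.

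\section{Introduction and statement of results}

Let $H_0$ be the operator $-\Delta$ on $L^2(\R^n)$, $n\ge 2$, and let $2\le q\le\infty$, $2\le p<\infty$. The free Schr\"odinger and wave groups obey the Strichartz estimates (see \cite{KT})
$$\|e^{itH_0}f\|_{L^q(\R;L^p)}\le C\|f\|_{L^2},\qquad \frac2q+\frac np=\frac n2,\eqno{(1.1)}$$
$$\|e^{it\sqrt{H_0}}H_0^{-s/2}f\|_{L^q(\R;L^p)}\le C\|f\|_{L^2},\qquad \frac2q+\frac{n-1}p=\frac{n-1}2,\eqno{(1.2)}$$
where $s=\frac{n+1}2(\frac12-\frac1p)$. Put
$$p_n=\frac{2(n+1)}{n-1},\qquad \sigma(p)=\max\left\{\frac{n-1}2\Big(\frac12-\frac1p\Big),\ n\Big(\frac12-\frac1p\Big)-\frac12\right\}.$$
The Stein--Tomas theorem \cite{St} gives, for bounded Borel functions $g$,
$$\|g(\sqrt{H_0})\|^2_{L^2\to L^p}\le C\int_0^\infty|g(\lambda)|^2\lambda^{2\sigma(p)}d\lambda,\qquad p\ge p_n.\eqno{(1.3)}$$
Our aim is to extend these bounds to domains with flat faces in any dimension.

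By a {\it polyhedral domain} we mean the interior $\Omega$ of a finite union of convex polyhedra. Each of them is a finite intersection of closed half-spaces and has non-empty interior. We call $\Omega$ a {\it polyhedral cone} if the boundaries of all these half-spaces pass through the origin. We assume neither convexity nor Lipschitz regularity of $\Omega$, and the angles are arbitrary. We denote by $H$ the Dirichlet or the Neumann Laplacian on $\Omega$, that is, the operator associated with the form $\int_\Omega|\nabla u|^2$ on $H^1_0(\Omega)$ or on $H^1(\Omega)$. Our first result concerns cones.

\begin{Theorem} Let $\Omega\subset\R^n$ be a polyhedral cone and let $2\le p<\infty$, $2\le q\le\infty$. There is a constant $C=C(\Omega,p)$ such that, for every $\sigma$-finite measure space $T$ and every bounded measurable function $F(t,\lambda)$ on $T\times[0,\infty)$,
$$\|F(t,H)\|_{L^2(\Omega)\to L^q(T;L^p(\Omega))}\le C\,\|F(t,H_0)\|_{L^2(\R^n)\to L^q(T;L^p(\R^n))}.\eqno{(1.4)}$$
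In particular, (1.1), (1.2) and (1.3) hold with $H_0$ replaced by $H$.
\end{Theorem}

For (1.2) one applies (1.4) to the multiplier cut off to $\lambda\ge\varepsilon$ and lets $\varepsilon\to0$. For (1.3) one takes $T$ to be a point. We will use the cones as models for general polyhedra.

\begin{Theorem} Let $\Omega\subset\R^n$ be a bounded polyhedral domain. For $(q,p)$ as in (1.1) we have
$$\|e^{itH}f\|_{L^q([0,1];L^p(\Omega))}\le C\|(1+H)^{\frac1{2q}}f\|_{L^2}.\eqno{(1.5)}$$
For $(q,p,s)$ as in (1.2), the solutions of $(\partial_t^2+H)u=0$ satisfy
$$\|u\|_{L^q([0,1];L^p(\Omega))}\le C\|(1+H)^{\frac s2}u(0)\|_{L^2}+C\|(1+H)^{\frac{s-1}2}\partial_tu(0)\|_{L^2}.\eqno{(1.6)}$$
Finally, for all $\lambda\ge1$ and $2\le p\le\infty$,
$$\|{\bf 1}_{[\lambda,\lambda+1]}(\sqrt H)\|_{L^2(\Omega)\to L^p(\Omega)}\le C\lambda^{\sigma(p)}.\eqno{(1.7)}$$
\end{Theorem}

Thus an $L^2$-normalized eigenfunction with eigenvalue $\lambda^2$ is $O(\lambda^{\frac{n-1}2})$ uniformly up to the edges and the vertices.

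Suppose now that $\R^n\setminus\Omega$ is compact. We consider two assumptions. The first is that, for some $k\ge0$ and every $\chi\in C_0^\infty(\R^n)$,
$$\|\chi(H-z)^{-1}\chi\|_{L^2\to L^2}\le C_\chi(1+|z|)^{\frac{k-1}2},\qquad {\rm Im}\,z\ne0.\eqno{(1.8)}$$
The second is that the obstacle is star-shaped:
$$H\ \mbox{is the Dirichlet Laplacian and}\quad c\,\Omega\subset\Omega\quad\mbox{for all }c\ge1.\eqno{(1.9)}$$
Under (1.9) we set $k=0$. After a translation, (1.9) covers the Dirichlet problem outside any convex polytope.

\begin{Theorem} Let $n\ge3$ and let $\Omega$ be a polyhedral domain with compact complement. Assume (1.8) or (1.9). Then, for all $(q,p)$ as in (1.1), including $q=2$,
$$\|e^{itH}f\|_{L^q(\R;L^p(\Omega))}\le C\|(1+H)^{\frac k{2q}}f\|_{L^2}.\eqno{(1.10)}$$
In particular, no derivative is lost outside a star-shaped polyhedron.
\end{Theorem}

On closed manifolds, (1.5) is due to Burq, G\'erard and Tzvetkov \cite{BGT} and (1.7) to Sogge \cite{So}. For smooth convex domains, (1.6) and (1.7) are false in general (see \cite{I1}, \cite{SS}). The known estimates for general smooth boundaries involve larger losses or fewer exponents (see \cite{BSS}, \cite{SS}). Outside a smooth strictly convex obstacle, Schr\"odinger estimates without loss were proved in \cite{I2}. None of these results allows corners.

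When $n=2$, corners are well understood. Ford \cite{F} proved (1.1) on flat cones, and Blair, Ford, Herr and Marzuola \cite{BFHM} deduced (1.5) on polygons. Blair, Ford and Marzuola obtained the wave estimates in \cite{BFM1} and the cluster estimates in \cite{BFM2}. Exterior polygonal domains were treated by Baskin, Marzuola and Wunsch \cite{BMW}. These works rely on explicit kernels, which are available because the cross-section of the cone is one-dimensional. In higher dimensions much is known for cones over smooth closed manifolds (see \cite{HZ}, \cite{ZZ}, \cite{JZ}). The cross-section of a polyhedral cone, however, has corners of its own, and a wave can be diffracted repeatedly by edges that meet. Apart from domains that reduce to known cases by reflections or by taking products, we are not aware of an earlier proof of (1.5), (1.6) or (1.7) for $n\ge3$, even in a general tetrahedron.

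Our passage from cones to general domains resembles the scheme used by Cardoso, Cuevas and Vodev \cite{CCV} for perturbations of the Laplacian on $\R^n$. No parametrix is built for the true group. It is compared with a model group through Duhamel's formula, and it enters the remainder only through a weighted space-time $L^2$ norm. That norm is controlled by a resolvent bound such as (1.8), which is modelled on an assumption in \cite{CCV} and whose strength determines the loss of derivatives. We combine this comparison with the time slicing of \cite{BGT}, \cite{ST} and with the localization to cones used in \cite{BFHM}, \cite{BMW}.

The new ingredient is the estimate for the models, Theorem 1.1. As in the work of Cheeger and Taylor \cite{CT}, we write a Bessel function of the angular operator as an integral of the wave group of the cross-section. We cut this integral into short arcs. On each arc, finite speed of propagation replaces the cone by one of its tangent cones, and the cutoff to the arc becomes a convolution in the radial variable. An induction then ends at the half-space. Since the diffracted waves are never computed, the method does not give fixed-time $L^1\to L^\infty$ decay, and we make no claim about it.

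\section{Study of the operator $F(t,H)$ on a cone}

Theorem 1.1 is the case $m=n$ of the next statement. Throughout this section $M$ denotes the operator norm on the right of (1.4), which we may assume finite. No constant depends on $F$, $T$ or $q$.

\begin{prop} Let $1\le m\le n$, $\ell=n-m$, and let $\Gamma\subset\R^m$ be a polyhedral cone. Then (1.4) holds for $\Omega=\Gamma\times\R^\ell$.
\end{prop}

{\it Proof.} We use induction on $m$. If $m=1$, then $\Omega$ is $\R^n$ or a half-space, and (1.4) follows by odd or even reflection. Let $m\ge2$ and assume the assertion for $m-1$.

Write the points of $\Omega$ as $(r\theta,y)$, where $r>0$, $\theta\in\Sigma:=\Gamma\cap{\bf S}^{m-1}$ and $y\in\R^\ell$. Then $H=H_\Gamma+|D_y|^2$, where $H_\Gamma$ is the Laplacian on $\Gamma$. Let $\Delta_\Sigma$ be the Laplace--Beltrami operator on $\Sigma$ with the same boundary condition, and set
$$\nu_0=\frac{m-2}2,\qquad \nu=(-\Delta_\Sigma+\nu_0^2)^{1/2}.$$
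This operator has discrete spectrum (see the appendix). We use the letter $\nu$ for its eigenvalues as well.

Apply the Littlewood--Paley inequality (A.2) for $H_\Gamma$ at fixed $(t,y)$. Since $p,q\ge2$, Minkowski's inequality gives
$$\|F(t,H)f\|^2_{L^qL^p}\le C\sum_{j\in{\bf Z}}\|F(t,H)\varphi(2^{-j}\sqrt{H_\Gamma})f\|^2_{L^qL^p},$$
where $\varphi\in C_0^\infty((1,4))$. A dilation by $2^j$ preserves $\Omega$, replaces $F$ by $F(t,4^j\,\cdot)$, and multiplies both sides of (1.4) by the same factor. It is therefore enough to prove
$$\|F(t,H)f\|_{L^qL^p}\le CM\|f\|_{L^2}\quad\mbox{when}\quad f={\bf 1}_{[1,4]}(\sqrt{H_\Gamma})f.\eqno{(2.1)}$$

Given a function $K(r,\mu,\nu)$ and $a\in L^2([1,4]\times\Sigma\times\R^\ell)$, with norm $\|a\|$, define
$$S[K]a\,(t,r,\theta,y)=\int_1^4K(r,\mu,\nu)F(t,\mu^2+|D_y|^2)\,a(\mu,\theta,y)\,d\mu.$$
As $m\ge2$, the functions vanishing near the vertex are dense in the form domain of $H_\Gamma$. Hence $H_\Gamma$ is diagonalized by the Hankel transforms of order $\nu$ (see \cite{CT}). This means that the functions $f$ in (2.1) correspond bijectively to the functions $a$, with
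$$F(t,H)f=r^{-\nu_0}S[J_\nu(\mu r)]a,\qquad \|f\|_{L^2}^2=\int_1^4\|a(\mu,\cdot,\cdot)\|_{L^2}^2\frac{d\mu}\mu.\eqno{(2.2)}$$
Denote by $\|w\|_Z$ the norm of $r^{-\nu_0}w$ in $L^q(T;L^p(\Omega\cap\{r\ge1\}))$. In terms of $w$, the radial measure is $r^\beta dr$ with $\beta=m-1-p\nu_0$. We say that $K$ is {\it negligible} if
$$|K|+|\partial_rK|\le C_N(r+\nu)^{-N}\qquad\mbox{for all }N\mbox{ and all }r\ge1,\ 1\le\mu\le4,\ \nu\ge0.$$
For $\gamma\in C_0^\infty((-\pi,\pi))$ put
$$j_\gamma(\rho,\nu)=\frac1{2\pi}\int\gamma(\alpha)e^{i(\rho\sin\alpha-\nu\alpha)}d\alpha.\eqno{(2.3)}$$
We need two lemmas. They hold for every polyhedral cone in $\R^m$ and are proved at the end of the section.

\begin{lemma} For $f$ as in (2.1), the norm of $F(t,H)f$ in $L^q(T;L^p(\Omega\cap\{r\le1\}))$ is at most $CM\|f\|_{L^2}$. If $K$ is negligible, then $\|S[K]a\|_Z\le CM\|a\|$.
\end{lemma}

\begin{lemma} Suppose that (1.4) holds on $\Gamma\times\R^\ell$. Let $\gamma\in C_0^\infty((-\pi,\pi))$ be constant near $\pi/2$ and constant near $-\pi/2$. Then
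$$\|S[j_\gamma(\mu r,\nu)]a\|_Z\le C_\gamma M\|a\|.$$
\end{lemma}

Fix $\theta_0\in\overline\Sigma$. Among the convex cones defining $\Gamma$, keep those containing $\theta_0$, and in each of them keep only the half-spaces whose boundary contains $\theta_0$. This defines a polyhedral cone $\Gamma'\subset\R^m$ which agrees with $\Gamma$ near $\theta_0$ and is invariant under translations along $\theta_0$. Hence $\Gamma'\times\R^\ell$ is isometric to $\Gamma''\times\R^{\ell+1}$ for a polyhedral cone $\Gamma''\subset\R^{m-1}$. By the induction hypothesis, Lemma 2.3 applies to $\Gamma'$. We mark the objects attached to $\Gamma'$ with a prime.

Choose $0<\delta<\pi/4$ so that $\Sigma$ and $\Sigma'$ agree in the spherical ball $B(\theta_0,3\delta)$. Let $\chi$ be the characteristic function of $B(\theta_0,\delta)$, and let $\widetilde\chi\in C_0^\infty(B(\theta_0,3\delta))$ equal $1$ on $B(\theta_0,5\delta/2)$. By the compactness of $\overline\Sigma$, (2.2) and Lemma 2.2, the bound (2.1) will follow from
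$$\|\chi S[J_\nu(\mu r)]a\|_Z\le CM\|a\|.\eqno{(2.4)}$$

Finite speed of propagation (see the appendix) gives, for $|\tau|\le\delta$,
$$\chi\cos(\tau\nu)=\chi\cos(\tau\nu')\widetilde\chi,\qquad \chi\frac{\sin(\tau\nu)}\nu=\chi\frac{\sin(\tau\nu')}{\nu'}\widetilde\chi.\eqno{(2.5)}$$
Multiplication by $\widetilde\chi$ maps the form domain $D(\nu')$ boundedly into $D(\nu)$. By duality,
$$\|(1+\nu')^{-1}\widetilde\chi\,\nu\|_{L^2(\Sigma)\to L^2(\Sigma')}\le C.\eqno{(2.6)}$$

Let $g\in C_0^\infty((-\delta,\delta))$ be even and equal to $1$ near $0$, and put $\gamma_\pm(\alpha)=g(\alpha\mp\pi/2)$. Choose finitely many $\gamma_l\in C_0^\infty((-\pi/2,\pi/2))$, each supported within distance $\delta$ of some point $\alpha_l$, so that $\gamma_++\gamma_-+\sum_l\gamma_l=1$ near $[-\pi/2,\pi/2]$. By Lemma A.1(c), the function
$$J_\nu(\mu r)-j_{\gamma_+}(\mu r,\nu)-j_{\gamma_-}(\mu r,\nu)-\sum_lj_{\gamma_l}(\mu r,\nu)$$
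is negligible. So it suffices to prove (2.4) with $J_\nu$ replaced by each of these pieces. The identities below involve operators acting only in $\theta$. These commute with $F(t,\mu^2+|D_y|^2)$ and with the integration in $\mu$.

Consider first $\gamma_\pm$. Since $g$ is even, for every real $\nu$ we have
$$e^{\pm i\pi\nu/2}j_{\gamma_\pm}(\rho,\nu)=\frac1{2\pi}\int g(\tau)e^{\pm i\rho\cos\tau}\cos(\tau\nu)\,d\tau.$$
Using this for both $\nu$ and $\nu'$, together with (2.5), we get
$$\chi j_{\gamma_\pm}(\rho,\nu)a=\chi j_{\gamma_\pm}(\rho,\nu')b,\qquad b=e^{\pm i\pi\nu'/2}\,\widetilde\chi\,e^{\mp i\pi\nu/2}a.\eqno{(2.7)}$$
As $\|b\|\le C\|a\|$, the required bound follows from Lemma 2.3 for $\Gamma'$.

Consider now $\gamma_l$. Put $a_l=e^{-i\alpha_l\nu}a$ and $\tau=\alpha-\alpha_l$. Let $\Pi$ be the orthogonal projection onto $\ker\nu'$, which is zero if $m\ge3$. For $\alpha\in{\rm supp}\,\gamma_l$, (2.5) yields
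\begin{align*}
\chi e^{-i\alpha\nu}a&=\chi\Big(\cos(\tau\nu')\widetilde\chi a_l-i\frac{\sin(\tau\nu')}{\nu'}\widetilde\chi\nu a_l\Big)\\
&=\chi\big(e^{-i\alpha\nu'}b_++e^{i\alpha\nu'}b_-+\tau e^{-i\alpha\nu'}b_0\big),
\end{align*}
where
$$b_\pm=\tfrac12e^{\pm i\alpha_l\nu'}\big(\widetilde\chi a_l\pm(\nu')^{-1}(1-\Pi)\widetilde\chi\nu a_l\big),\qquad b_0=-i\Pi\widetilde\chi\nu a_l.$$
The spectrum of $\nu'$ is discrete, so (2.6) gives $\|b_\pm\|+\|b_0\|\le C\|a\|$. With $\widetilde\gamma_l(\alpha)=(\alpha-\alpha_l)\gamma_l(\alpha)$ we obtain
$$\chi j_{\gamma_l}(\rho,\nu)a=\chi\big(j_{\gamma_l}(\rho,\nu')b_++j_{\gamma_l}(\rho,-\nu')b_-+j_{\widetilde\gamma_l}(\rho,\nu')b_0\big).\eqno{(2.8)}$$
The functions $\gamma_l$ and $\widetilde\gamma_l$ vanish near $\pm\pi/2$, so the first and third terms are handled by Lemma 2.3 for $\Gamma'$. The second term has a negligible kernel by Lemma A.1(b), and is handled by Lemma 2.2 for $\Gamma'$. This proves (2.4) and completes the induction.
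\eproof

{\it Proof of Lemma 2.2.} We first show that, for $b\in L^2([1,4]\times\R^\ell)$,
$$\Big\|\int_1^4F(t,\mu^2+|D_y|^2)b(\mu,y)\,d\mu\Big\|_{L^q(T;L^p(\R^\ell))}\le CM\|b\|_{L^2}.\eqno{(2.9)}$$
Let $f_0\in L^2(\R^m_x\times\R^\ell_y)$ have Fourier transform $|\xi|^{1-m}b(|\xi|,y)$ in $x$, and set $v=F(t,H_0)f_0$. The integral in (2.9) is a constant multiple of $v(t,0,y)$. The $x$-frequencies of $v$ lie in $|\xi|\le4$, so Bernstein's inequality gives $|v(t,0,y)|\le C\|v(t,\cdot,y)\|_{L^p(\R^m)}$. Now (2.9) follows from the definition of $M$.

Let $w=S[K]a$ and expand it in an orthonormal basis of eigenfunctions of $\nu$, with eigenvalues $\nu_j$, $j\ge1$, and coefficients $w_j$. By (A.3),
$$\|w\|_{L^p(\Sigma)}\le C\Big(\sum_j(1+\nu_j)^{2m}|w_j|^2\Big)^{1/2}.$$
Since $p,q\ge2$, Minkowski's inequality lets us apply (2.9) to each $w_j$. Write $[w]_r$ for the norm of $w(t,r,\cdot,\cdot)$ in $L^p(\Sigma\times\R^\ell)$, viewed as a function of $t$. We obtain, for each fixed $r$,
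$$\big\|[w]_r\big\|_{L^q(T)}\le CM\|a\|\,\sup_{\mu,\nu}\,(1+\nu)^m|K(r,\mu,\nu)|.\eqno{(2.10)}$$
The same holds for $\partial_rw$ with $\partial_rK$ in place of $K$.

Take $K=r^{-\nu_0}J_\nu(\mu r)$ and $r\le1$. As $\nu\ge\nu_0$, the power series of $J_\nu$ shows that
$$|K|+|r\partial_rK|\le C(1+\nu)\frac{2^\nu}{\nu!}\le C'(1+\nu)^{-m},$$
where $\nu!$ is defined by Euler's gamma function. Moreover,
$$\Big(\int_0^1[w]_r^p\,r^{m-1}dr\Big)^{1/p}\le\sup_{r\le1}r^{1/p}[w]_r\le\int_0^1r^{1/p-1}\big([w]_r+[r\partial_rw]_r\big)dr.$$
Taking the norm in $L^q(T)$ under the last integral and using (2.10), we get the first assertion.

If $K$ is negligible, then $[w]_r\le\int_r^\infty[\partial_rw]_{r_1}dr_1$. Hence, for $N$ large,
$$\Big(\int_1^\infty[w]_r^p\,r^\beta dr\Big)^{1/p}\le C\int_1^\infty r^N[\partial_rw]_r\,dr,$$
and the second assertion follows in the same way.
\eproof

{\it Proof of Lemma 2.3.} Fix $\gamma_*\in C_0^\infty((-\pi,\pi))$ equal to $1$ near $[-\pi/2,\pi/2]$. The hypothesis, (2.2), Lemma A.1(c) and Lemma 2.2 give
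$$\|S[j_{\gamma_*}(\mu r,\nu)]a\|_Z\le CM\|a\|\qquad\mbox{for all }a.\eqno{(2.11)}$$
Since $\gamma$ is constant near each of the points $\pm\pi/2$, there is $\psi\in C_0^\infty(\R)$ with $\gamma(\alpha)=\psi(\sin\alpha)$ near $[-\pi/2,\pi/2]$. By Lemma A.1(b) and Lemma 2.2, we may replace $\gamma$ by $\gamma_*(\alpha)\psi(\sin\alpha)$. Write $\psi(\xi)=\int\kappa(\rho)e^{-i\rho\xi}d\rho$ with $\kappa$ a Schwartz function. Then (2.3) gives
$$j_\gamma(\mu r,\nu)=\int_\R\mu\kappa(\mu(r-r_1))\,j_{\gamma_*}(\mu r_1,\nu)\,dr_1=K_1+K_2,$$
where $K_1$ is the integral over $r_1<1$ and $K_2$ the integral over $r_1\ge1$.

If $r\ge1>r_1$, then $1+r-r_1\ge(r+|r_1|)/2$. Together with Lemma A.1(a), this shows that $K_1$ is negligible.

For $K_2$ put $a_\tau=\mu\kappa(\mu\tau)a$, so that $\|a_\tau\|\le C_N(1+|\tau|)^{-N}\|a\|$. We have
$$S[K_2]a\,(r)=\int_\R{\bf 1}_{\{r-\tau\ge1\}}\big(S[j_{\gamma_*}]a_\tau\big)(r-\tau)\,d\tau.$$
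When $r\ge1$ and $r-\tau\ge1$, we have $r^\beta\le(1+|\tau|)^{|\beta|}(r-\tau)^\beta$. By Minkowski's inequality and (2.11),
$$\|S[K_2]a\|_Z\le CM\int_\R(1+|\tau|)^{|\beta|/p}\|a_\tau\|\,d\tau\le C'M\|a\|.$$
\eproof

\section{Space-time estimates on weighted $L^2$ spaces}

For $0<h\le1$ let ${\cal H}_h$ be the spectral subspace of $\sqrt{1+H}$ corresponding to the interval $[1/(2h),2/h]$. Put $\Omega_R=\Omega\cap\{|x|<R\}$ and, for $u=e^{itH}f$,
$$E_R(t)=\int_{\Omega_R}\big(|u(t,x)|^2+h^2|\nabla u(t,x)|^2\big)dx.$$
On any polyhedral domain the conservation laws give
$$E_R(t)\le C\|f\|_{L^2}^2,\qquad f\in{\cal H}_h.\eqno{(3.1)}$$
On exterior domains we need a bound integrated in time.

\begin{Theorem} Under the assumptions of Theorem 1.3, for every $R>0$ we have
$$\int_{-\infty}^\infty E_R(t)\,dt\le C_Rh^{1-k}\|f\|^2_{L^2},\qquad f\in{\cal H}_h,\quad 0<h\le1.\eqno{(3.2)}$$
\end{Theorem}

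{\it Proof.} Let $\chi\in C_0^\infty(\{|x|<R+1\})$ be real and equal to $1$ for $|x|\le R$.

Assume (1.8). Kato's smoothness theorem (see \cite{RS}, Section XIII.7) bounds $\int\|\chi u\|^2_{L^2}dt$ by $C\|f\|_{L^2}^2$ times the supremum of $\|\chi(H-z)^{-1}\chi\|$ over the non-real $z$ with ${\rm Re}\,z$ in the spectral interval of $f$ and $|{\rm Im}\,z|\le1$. Thus, for any cutoff,
$$\int\|\chi u\|_{L^2}^2dt\le Ch^{1-k}\|f\|^2_{L^2}.$$
Pairing $Hu$ with $\chi^2u$ gives
$$\|\chi\nabla u\|_{L^2}^2\le2\|\chi Hu\|_{L^2}\|\chi u\|_{L^2}+4\|u\nabla\chi\|_{L^2}^2.$$
Since $Hf\in{\cal H}_h$ and $\|Hf\|_{L^2}\le4h^{-2}\|f\|_{L^2}$, (3.2) follows.

Assume (1.9). We use the commutator argument of Morawetz \cite{M}; see \cite{PV} for the Schr\"odinger equation and \cite{CM} for non-smooth obstacles. We give it in a form that needs no boundary regularity. Let $\rho=\langle x\rangle=(1+|x|^2)^{1/2}$ and
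$$A=\nabla\rho\cdot\nabla+\tfrac12\Delta\rho,\qquad Q(v)=2\int\rho''(\nabla v,\nabla\overline v)\,dx-\frac12\int(\Delta^2\rho)|v|^2dx.$$
We have $\rho''\ge\rho^{-3}I$ and
$$-\Delta^2\rho=(n-1)(n-3)\rho^{-3}+6(n-3)\rho^{-5}+15\rho^{-7}.$$
As $n\ge3$, it follows that $Q(v)\ge c_R\|v\|^2_{H^1(\Omega_R)}$. We claim that
$$Q(v)\le2\,{\rm Re}\,\langle Hv,Av\rangle,\qquad v\in D(H).\eqno{(3.3)}$$

Extend functions by zero to $\R^n$ and let $U_\tau=e^{-\tau A}$. This unitary group is strongly continuous on $H^1(\R^n)$ and transports supports along the flow of $\nabla\rho=x/\rho$. By (1.9), it preserves $H_0^1(\Omega)$ for $\tau\ge0$. For $v\in C_0^\infty(\R^n)$, integration by parts gives $Q(v)=2{\rm Re}\,\langle-\Delta v,Av\rangle$. Hence
$$\|\nabla U_\tau v\|_{L^2}^2-\|\nabla v\|_{L^2}^2=-\int_0^\tau Q(U_{\tau_1}v)\,d\tau_1,$$
and by density this holds for all $v\in H^1(\R^n)$. If $v\in D(H)$ and $\tau>0$, the left side is at least
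$$2\,{\rm Re}\,\langle\nabla v,\nabla(U_\tau v-v)\rangle=2\,{\rm Re}\,\langle Hv,U_\tau v-v\rangle.$$
Dividing by $\tau$ and letting $\tau\to0$ proves (3.3).

For $f\in{\cal H}_h$ we have
$$i\frac d{dt}\langle Au,u\rangle=2\,{\rm Re}\,\langle Hu,Au\rangle,\qquad |\langle Au,u\rangle|\le Ch^{-1}\|f\|^2_{L^2}.$$
Integrating (3.3) in time, we find that for every $R$
$$\int\|u\|^2_{H^1(\Omega_R)}dt\le C_Rh^{-1}\|f\|_{L^2}^2.\eqno{(3.4)}$$
This bounds the gradient part of (3.2). For the other part put $w=(1+H)^{-1}u$. Then
$$\|\chi u\|^2_{L^2}=\langle(1+H)w,\chi^2u\rangle\le C\|w\|_{H^1(\Omega_{R+1})}\|u\|_{H^1(\Omega_{R+1})}.$$
We apply (3.4) to $u$ and to $w$. Since $\|w(0)\|_{L^2}\le4h^2\|f\|_{L^2}$, we get $\int\|\chi u\|^2_{L^2}dt\le Ch\|f\|_{L^2}^2$.
\eproof

\section{Strichartz and spectral cluster estimates}

We begin by bounding the Strichartz norms by the $L^2$ quantity of Section 3.

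\begin{prop} Let $\Omega$ be a polyhedral domain, $R>0$, and $(q,p)$ as in (1.1). Let $I$ be an interval of length $h\le1$, and $I^*$ the concentric interval of length $3h$. Then $u=e^{itH}f$, $f\in D(H)$, satisfies
$$\|u\|^2_{L^q(I;L^p(\Omega_R))}\le Ch^{-1}\int_{I^*}E_{R+1}(t)\,dt,\eqno{(4.1)}$$
with $C$ independent of $f$, $h$ and $I$.
\end{prop}

{\it Proof.} Given $x_0\in\overline{\Omega_R}$, there are $0<\delta<1/3$ and a polyhedral cone $\Gamma$ such that $\Omega$ agrees with $x_0+\Gamma$ in the ball $B(x_0,3\delta)$. Let $H'$ be the Laplacian on $x_0+\Gamma$. Let $\chi\in C_0^\infty(B(x_0,3\delta))$ be a function of $|x-x_0|$ equal to $1$ on $B(x_0,5\delta/2)$. For $v\in D(H)$ we have $\chi v\in D(H')$ and
$$H'(\chi v)=\chi Hv-2\nabla\chi\cdot\nabla v-(\Delta\chi)v.\eqno{(4.2)}$$
Indeed, for $w$ in the form domain of $H'$,
$$\int\nabla(\chi v)\cdot\nabla\overline w=\int\chi(Hv)\overline w-\int(\nabla\chi\cdot\nabla v)\overline w+\int v\nabla\chi\cdot\nabla\overline w.$$
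The field $\nabla\chi$ is radial, so the last term can be integrated by parts along the rays from $x_0$ without any boundary term. This gives (4.2).

Take $\eta\in C_0^\infty(I^*)$ with $\eta=1$ on $I$, $|\eta|\le1$ and $|\eta'|\le C/h$. By (4.2) and Duhamel's formula,
$$\eta\chi u(t)=\int_{-\infty}^te^{i(t-\tau)H'}G(\tau)\,d\tau,\qquad G=\eta'\chi u+i\eta\big(2\nabla\chi\cdot\nabla u+(\Delta\chi)u\big).$$
By Theorem 1.1, the estimate (1.1) holds for $H'$. Minkowski's inequality then gives
$$\|\eta\chi u\|_{L^qL^p}\le C\int\|G(\tau)\|_{L^2}d\tau\le Ch^{-1}\int_{I^*}E_{R+1}(\tau)^{1/2}d\tau.$$
The Cauchy--Schwarz inequality and a finite covering of $\overline{\Omega_R}$ finish the proof.
\eproof

{\it Proof of Theorem 1.2.} Take $R$ with $\Omega_R=\Omega$, and cover $[0,1]$ by $O(1/h)$ intervals of length $h$. For $f\in{\cal H}_h$, (4.1) and (3.1) give
$$\|e^{itH}f\|_{L^q([0,1];L^p)}\le Ch^{-1/q}\|f\|_{L^2}.$$
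Summing over dyadic $h$ by means of (A.2) for $L=1+H$, we obtain (1.5).

For the other two estimates, let $x_0$, $\delta$, $\chi$ and $H'$ be as in the previous proof. It suffices to work in $B(x_0,\delta)$. In (1.2) we always have $0\le s<1$. Apply Theorem 1.1 with $T=[0,\delta]$ to the multipliers
$$\cos(t\sqrt\lambda)(1+\lambda)^{-s/2},\qquad \frac{\sin(t\sqrt\lambda)}{\sqrt\lambda}(1+\lambda)^{(1-s)/2}.$$
On $\R^n$ they are bounded from $L^2$ to $L^q(T;L^p)$, by (1.2) at high frequencies and by Bernstein's inequality at low ones. Hence (1.6) holds for $H'$ on the time interval $[0,\delta]$.

By finite speed of propagation, $u$ agrees on $[0,\delta]\times B(x_0,\delta)$ with the solution on the cone having data $\chi u(0)$, $\chi\partial_tu(0)$. Multiplication by $\chi$ is bounded from the Sobolev space of order $s'$ of $H$ to that of $H'$ for $s'=1$, and by duality for $s'=-1$. By interpolation this holds for all $|s'|\le1$. This proves (1.6) on a short time interval. We iterate, using that the norm on the right of (1.6) stays bounded under the evolution for $0\le t\le1$.

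Now let $u={\bf 1}_{[\lambda,\lambda+1]}(\sqrt H)f$. By (4.2),
$$\|(H'-\lambda^2-i\lambda)\chi u\|_{L^2}\le C\lambda\|f\|_{L^2}.$$
By (1.3) for $H'$, and since $2\sigma(p_n)<1$,
$$\|(H'-\lambda^2-i\lambda)^{-1}\|^2_{L^2\to L^{p_n}}\le C\int_0^\infty\frac{\mu^{2\sigma(p_n)}\,d\mu}{(\mu^2-\lambda^2)^2+\lambda^2}\le C'\lambda^{2\sigma(p_n)-2}.$$
This gives (1.7) for $p=p_n$, and interpolation with $L^2$ gives it for $p<p_n$. If $p>p_n$, write $u=e^{-H/\lambda^2}\widetilde u$, where $\widetilde u$ lies in the same cluster and $\|\widetilde u\|_{L^2}\le C\|f\|_{L^2}$. By (A.1),
$$\|u\|_{L^p}\le C\lambda^{n/p_n-n/p}\|\widetilde u\|_{L^{p_n}},$$
and $\sigma(p_n)+n/p_n-n/p=\sigma(p)$.
\eproof

{\it Proof of Theorem 1.3.} Put $p_*=\frac{2n}{n-2}$. It suffices to show that
$$\|u\|_{L^2(\R;L^{p_*}(\Omega))}\le Ch^{-k/2}\|f\|_{L^2},\qquad u=e^{itH}f,\quad f\in{\cal H}_h.\eqno{(4.3)}$$
Indeed, H\"older's inequality and the conservation of the $L^2$ norm then bound the $L^qL^p$ norm by $Ch^{-k/q}\|f\|_{L^2}$, and (A.2) yields (1.10).

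Choose $\chi\in C_0^\infty(\{|x|<R\})$ equal to $1$ near $\R^n\setminus\Omega$. Sum (4.1), with $q=2$, over a partition of $\R$ into intervals of length $h$. By (3.2), we obtain (4.3) with $\Omega$ replaced by $\Omega_R$.

It remains to estimate $v=(1-\chi)u$, which we compare with the free group. Writing ${\cal D}G=\int_0^te^{i(t-\tau)H_0}G(\tau)d\tau$, we have $v=e^{itH_0}v(0)+{\cal D}G$, where
$$G=-i\big(2\nabla\chi\cdot\nabla u+(\Delta\chi)u\big)=-2i\,{\rm div}(u\nabla\chi)+i(\Delta\chi)u.$$
The first term of $v$ is bounded by (1.1). For the second we use the following Euclidean estimate, valid for $n\ge3$ and $W$ supported in $\R\times\{|x|\le R\}$:
$$\|{\cal D}W\|_{L^2L^{p_*}}+\||D|^{1/2}{\cal D}W\|_{L^2L^{p_*}}\le C_R\|W\|_{L^2L^2}.\eqno{(4.4)}$$
The first bound follows from the inhomogeneous endpoint estimate of \cite{KT}. The second is the mixed Strichartz--smoothing estimate of Ionescu and Kenig \cite{IK}, in the form given in \cite{DFVV}.

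Let $\psi\in C_0^\infty(\R^n)$ equal $1$ near $0$. By Mikhlin's theorem, the operators $(1-\psi(hD))|D|^{-1/2}$ and $\psi(hD)\partial_{x_j}|D|^{-1/2}$ have norms $O(h^{1/2})$ and $O(h^{-1/2})$ on $L^{p_*}$. Use the first expression of $G$ for $(1-\psi(hD)){\cal D}G$ and the second for $\psi(hD){\cal D}G$. Then (4.4) and (3.2) give
\begin{align*}
\|{\cal D}G\|_{L^2L^{p_*}}&\le Ch^{1/2}\|G\|_{L^2L^2}+Ch^{-1/2}\|u\|_{L^2(\R\times\Omega_R)}\\
&\le Ch^{-1/2}\Big(\int E_R(t)\,dt\Big)^{1/2}\le Ch^{-k/2}\|f\|_{L^2}.
\end{align*}
This proves (4.3).
\eproof

\section*{Appendix}

We collect here the standard facts about $H$ used above, and then prove the bounds on the functions (2.3).

A convex polyhedron with non-empty interior has the uniform cone property. It therefore satisfies the Nash inequality
$$\|u\|_{L^2}^{2+4/n}\le C\|u\|_{H^1}^2\|u\|_{L^1}^{4/n}.$$
Summing over the pieces gives the same inequality on any polyhedral domain, whence $\|e^{-t(1+H)}\|_{L^1\to L^\infty}\le Ct^{-n/2}$. The Dirichlet and Neumann Laplacians on any open set satisfy the Davies--Gaffney estimate. This estimate is equivalent to propagation with speed at most one for the wave equation, and it upgrades the last bound to a Gaussian one (see \cite{CS}):
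$$|e^{-tL}(x,y)|\le Ct^{-n/2}e^{-c|x-y|^2/t},\qquad t>0,\eqno{(A.1)}$$
where $L=1+H$. On a cone, scaling shows that (A.1) also holds for $L=H$.

For a non-negative self-adjoint operator on an open subset of $\R^n$ satisfying (A.1), the Mikhlin--H\"ormander multiplier theorem holds on $L^p$, $1<p<\infty$ (see \cite{DOS}). Let $\varphi\in C_0^\infty((1,4))$ satisfy $\sum_j\varphi(2^{-j}\mu)=1$ for $\mu>0$. Our operators $L$ have trivial kernel, so Khintchine's inequality, duality and Minkowski's inequality give
$$\|u\|_{L^p}^2\le C\sum_{j\in{\bf Z}}\|\varphi(2^{-j}\sqrt L)u\|_{L^p}^2,\qquad u\in L^2,\quad 2\le p<\infty.\eqno{(A.2)}$$

The cross-section $\Sigma$ of a polyhedral cone in $\R^m$ is, up to a null set, a finite union of Lipschitz domains of ${\bf S}^{m-1}$. The same Nash argument gives $\|e^{-t\nu^2}\|_{L^2\to L^\infty}\le Ct^{-(m-1)/4}$ for $t\le1$. Hence $\nu$ has discrete spectrum and
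$$\|w\|_{L^\infty(\Sigma)}\le C\|(1+\nu)^mw\|_{L^2(\Sigma)}.\eqno{(A.3)}$$
Finite speed of propagation holds on $\Sigma$ as well. If $w$ is supported in $B(\theta_0,\delta)$ and $|\tau|\le\delta$, then $\cos(\tau\nu)w$ is supported in the closure of $B(\theta_0,2\delta)$. It therefore also solves the wave equation of $\Sigma'$, and equals $\cos(\tau\nu')w$. Taking adjoints gives the first identity in (2.5), and integrating in $\tau$ gives the second.

\medskip

\noindent
{\bf Lemma A.1.} {\it Let $\gamma\in C_0^\infty((-\pi,\pi))$, $\nu\ge0$ and $N\ge0$. The following bounds hold for the functions indicated and for their first derivatives in $\rho$.

{\rm (a)} $j_\gamma(\rho,\nu)=O((1+|\rho|)^N(1+\nu)^{-N})$ for all real $\rho$.

{\rm (b)} Let $\rho\ge1$. If $\gamma$ vanishes near $[-\pi/2,\pi/2]$, then $j_\gamma(\rho,\nu)=O((\rho+\nu)^{-N})$. If ${\rm supp}\,\gamma\subset(-\pi/2,\pi/2)$, then $j_\gamma(\rho,-\nu)=O((\rho+\nu)^{-N})$.

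{\rm (c)} Let $\rho\ge1$. If $\gamma=1$ near $[-\pi/2,\pi/2]$, then $J_\nu(\rho)-j_\gamma(\rho,\nu)=O((\rho+\nu)^{-N})$.}

\medskip

{\it Proof.} Differentiating in $\rho$ only multiplies the amplitude by $i\sin\alpha$, which affects none of the arguments. For (a), integrate $e^{-i\nu\alpha}$ by parts $N$ times.

For (b), the derivative of the phase is $\rho\cos\alpha-\nu$ in the first case, with $\cos\alpha\le-c<0$ on the support of $\gamma$. In the second case it is $\rho\cos\alpha+\nu$, with $\cos\alpha\ge c>0$. In both cases its modulus is at least $c(\rho+\nu)$, and the higher derivatives are $O(\rho)$. Repeated integration by parts gives the bounds.

For (c) we use Schl\"afli's formula (see \cite{W}, Section 6.2)
$$J_\nu(\rho)=\frac1{2\pi}\int_{\cal C}e^{i\phi(\alpha)}d\alpha,\qquad\phi(\alpha)=\rho\sin\alpha-\nu\alpha,$$
where ${\cal C}$ is the broken line through $-\pi-i\infty$, $-\pi$, $\pi$, $\pi-i\infty$. The difference $J_\nu-j_\gamma$ is the same integral with the amplitude $1-\gamma$, understood as $1$ on the two vertical rays. On the support of this amplitude, $\cos\alpha$ is real and at most $-c$. Therefore
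$$|\phi'|=\rho|\cos\alpha|+\nu\ge c(\rho+\nu),\qquad|\phi^{(j)}|\le C|\phi'|\quad(j\ge2).$$
We have $|e^{i\phi}|=1$ on the real segment and $|e^{i\phi}|\le e^{-\rho\sinh\tau}$ at the points $\pm\pi-i\tau$. Integrate by parts $N$ times along ${\cal C}$. The corners $\pm\pi$ give no contribution, because the integrand is holomorphic near them. The resulting integral is $O((\rho+\nu)^{-N})$.
\eproof

\end{document}
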